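\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Ent}{Ent}
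\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\AT}{AT}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\bary}{bary}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\atanh}{arctanh}

\begin{document}
\title{Sampling from the Sherrington--Kirkpatrick Model up to Criticality with General Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics samples from the Sherrington--Kirkpatrick model in $O(N\log N)$ steps at every inverse temperature $\beta<1$, for every coupling distribution with a finite fourth moment, and even after an adversarial perturbation of small operator norm. A weak fourth moment is necessary and sufficient for this running time to give inverse polynomial accuracy.
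\end{abstract}

\tableofcontents

\section{Introduction}

We consider sampling from the Sherrington--Kirkpatrick (SK) model when its couplings need not be Gaussian. Fix $0<\beta<1$ and a real random variable $\xi$ with mean $0$ and variance $1$. Let $J=J(\xi)$ be the symmetric $N\times N$ matrix with zero diagonal whose entries above the diagonal are independent copies of $\beta\xi/\sqrt N$. The SK model is the case $h=0$ of
\[
\mu_{J,h}(x)\propto\exp\Big(\tfrac12\langle x,Jx\rangle+\langle h,x\rangle\Big),\qquad x\in\{\pm1\}^N .
\]

For Gaussian $\xi$, Du, Huang, Mohanty and Rajaraman \cite{DHMR26} showed that simulated annealing, with $O(N\log N)$ Glauber steps at each of $O(N)$ temperatures, reaches total variation error $N^{-a}$ with probability $1-N^{-a}$ over $J$. Preprints of OpenAI \cite{Ope26a,Ope26b} give a spectral gap and cutoff for the Glauber dynamics itself, again for Gaussian $\xi$. The limiting free energy does not depend on the law of $\xi$, but mixing is much more delicate than the free energy. To our knowledge, even for $\pm1$ couplings rapid mixing was available only from deterministic criteria, which stop at about $\beta=1/2$.

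Our main result removes the Gaussian hypothesis. Write $\tmix(\delta)$ for the number of Glauber steps needed to reach total variation distance $\delta$ from the worst start.

\begin{theorem}\label{th:main}
Let $0<\beta<1$, and suppose that $t^4\,\bP(|\xi|>t)\to0$ as $t\to\infty$, which holds if $\E\xi^4<\infty$. There is $C=C(\beta,\xi)$ such that, with probability $1-o(1)$ over $J$, the Glauber dynamics for $\mu_{J,0}$ satisfies
\[
\tmix(\delta)\le CN\log(N/\delta)\qquad\text{for all }0<\delta<1 .
\]
If all moments of $\xi$ are finite, the exceptional probability is $O(N^{-a})$ for every $a>0$.
\end{theorem}

Since the start is arbitrary, every annealing schedule that ends with $C(a+1)N\log N$ steps at $\beta$ has error at most $N^{-a}$. Thus the main theorem of \cite{DHMR26} holds for every law with finite moments, and only its last stage is needed.

We deduce Theorem~\ref{th:main} from \emph{approximate tensorization of entropy}. A measure $\mu$ on $\{\pm1\}^N$ satisfies $\AT(C)$ if for all $f\ge0$,
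\[
\Ent_\mu f\le C\,\cD_\mu(f),\qquad \cD_\mu(f):=\sum_{i=1}^N\E_\mu\Ent_\mu(f\mid x_{-i}).
\]
We prove it in a robust form, in which the perturbations may depend on $J$.

\begin{theorem}\label{th:at}
Under the hypotheses of Theorem~\ref{th:main} there are $\eps,C>0$, depending only on $\beta$ and the law of $\xi$, such that the following holds with the probability stated there. For every symmetric $E$ with $\|E\|\le\eps$ and every $h$ with $\|h\|\le\eps\sqrt N$, the measure $\mu_{J+E,h}$ satisfies $\AT(C)$.
\end{theorem}

One might hope that a finite variance is enough. It is not, and we determine the exact condition. Let $\trel$ be the inverse spectral gap of the Glauber dynamics.

\begin{theorem}\label{th:sharp}
Let $0<\beta<1$ and let $\xi$ have mean $0$ and variance $1$. For $\mu_{J,0}$, the following are equivalent, where tightness is over the disorder as $N\to\infty$.
\begin{enumerate}[label=(\alph*),nosep]
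\item $\sup_{t>0}t^4\,\bP(|\xi|>t)<\infty$.
\item The least $C$ for which $\AT(C)$ holds is tight.
\item $\tmix(1/N)/(N\log N)$ is tight.
\item $\trel/N$ is tight.
\end{enumerate}
\end{theorem}

\subsection{Technical overview}

We run stochastic localization from $\mu_{J,0}$ to a product measure, and compare the mean of the localized measure with a solution of the Thouless--Anderson--Palmer (TAP) equation. A field is called \emph{stable} if the TAP Hessian is uniformly positive at every approximate solution. The proof has three parts.

\parhead{Stability for general disorder.} For Gaussian couplings, stability along the localization path comes from a first moment calculation that has no analogue for other laws. A Lindeberg argument transfers it, but only for test vectors whose mass is spread out. A semidefinite program then shows that the Hessian is positive after deleting a small fraction of the sites. We restore those sites with a Schur complement. This is possible because the approximate solutions are nearly determined by the couplings among the remaining sites.

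\parhead{From stability to entropy.} The true mean is a martingale, and the TAP solution is a martingale up to a controlled drift. The two coincide at the end of the path. Gronwall's inequality, run backward in time, shows that they are within $O(1)$ in Euclidean norm. No overlap concentration is needed. This bounds the entropy lost on typical paths, and a separate small-set estimate handles the exceptional ones.

\parhead{Heavy tails.} Both parts are carried out for bounded Lipschitz functions of a Gaussian. For general $\xi$, the matrix $J$ is a small operator norm perturbation of a matrix of this type, so a robust theorem finishes the proof. The danger is circularity: the permitted perturbation could shrink as the approximation improves. We avoid it by making the stability constants uniform over all good approximations, and by making the permitted perturbation depend on those constants alone.

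\subsection{Related work}

\parhead{Sampling from the SK model.} Spectral conditions give rapid mixing for $\beta<1/4$ \cite{BB19,EKZ22,CE22} and up to $\beta\approx0.295$ \cite{AKV24}. Wang \cite{Wan26} reached $\beta<1/2$, and Boban, Li and Oveis Gharan \cite{BLO26} went slightly beyond. For Gaussian disorder and all $\beta<1$, sampling was achieved in Wasserstein distance in \cite{EMS22,Cel24} and with total variation error $o(1)$ in \cite{LSS26}. Simulated annealing was analyzed in \cite{DHMR26} and by Hou, Liu and Yu \cite{HLY26}. The $O(N\log N)$ mixing time for Gaussian disorder is due to \cite{Ope26b}. What we add is universality, the exact tail condition, and robustness.

\parhead{Origins of the techniques.} Stochastic localization is due to Eldan \cite{Eld13}. We use the observation form of \cite{EM22}, the entropy framework of \cite{CE22}, and the removal of interactions from \cite{EKZ22}. Planting was applied to this problem in \cite{EMS22}, and the Sudakov--Fernique analysis of the TAP Hessian is from \cite{Cel24}.

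We owe several ideas to \cite{Ope26a}: stability at all approximate solutions, its Gaussian proof by a local volume bound and a scalar inequality, the TAP recursion started at a spin configuration, and the entropy estimate for reweighted paths. Section~\ref{sec:gauss} and Lemmas~\ref{lem:words} and~\ref{lem:stationary} are variants of results there, proved here in the form we need. For Gaussian disorder, a Lipschitz bound on the trace of the inverse Hessian, obtained by a smooth cutoff and chaining, appears in \cite{DLSS26,LSS26}; Lemma~\ref{lem:trace} extends it. Lindeberg's method for spin glasses goes back to \cite{CH06,Cha05}. Lemma~\ref{lem:delete} is in the spirit of Grothendieck--Pietsch factorization, and the last step of Section~\ref{sec:entropy} uses the decomposition of \cite{BB19}.

\parhead{Organization.} Section~\ref{sec:prelim} reduces the upper bounds to Theorems~\ref{th:stable} and~\ref{th:criterion}. Section~\ref{sec:gauss} treats the Gaussian planted model. The two theorems are proved in Sections~\ref{sec:stable} and~\ref{sec:entropy}. The appendix contains the deferred lemmas and the rest of Theorem~\ref{th:sharp}.

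\subsection{Future directions}

Our proof does not reach $\beta=1$. Also, Theorem~\ref{th:sharp} concerns only the optimal running time of single-site dynamics.

\begin{problem}
Is there a polynomial-time sampler for every $\beta<1$ when $\xi$ has only a finite variance? A natural candidate updates strongly coupled spins together.
\end{problem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item Constants $C,c>0$ are independent of $N$ and may change between lines, and $N$ is always large. An event is \emph{overwhelming} if its probability is at least $1-e^{-cN}$.
\item $\|\cdot\|$ is the Euclidean or operator norm, $\tr=N^{-1}\Tr$, and $\bar v=N^{-1}\sum_iv_i$. Scalar functions act on vectors entrywise, and a scalar added to a matrix is a multiple of $I$. We write $M_S$ for a principal submatrix and $\bary(\nu)$ for the mean of $\nu$.
\item A variable is \emph{regular} if it has mean $0$ and variance $1$ and is a bounded Lipschitz function of a standard Gaussian $g$. We realize $\xi$ as a function of the same $g$, so it is an $L^2$ limit of regular variables. All matrices $J(\cdot)$ are built from one array $(g_{ik})_{i<k}$.
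\end{itemize}
We use Gaussian concentration and the Sudakov--Fernique, Dudley, bounded differences and Hanson--Wright inequalities in their standard forms \cite{Ver18,RV13}.

\subsection{Glauber dynamics}

One step resamples a uniformly random spin from its conditional law. The Dirichlet form is $\cE_\mu/N$, where $\cE_\mu(f)=\sum_i\E_\mu\Var_\mu(f\mid x_{-i})$. The following are standard.
\begin{enumerate}[label=(G\arabic*)]
\item Under $\AT(C)$, each step contracts relative entropy by $1-1/(CN)$. If also $\min\mu\ge e^{-N^2}$, then $\tmix(\delta)=O(CN\log(N/\delta))$.
\item $\cE_\mu(\sqrt f)\le\cD_\mu(f)$. If $\E_\mu f=1$, then $\E_\mu(\sqrt f-1)^2\le\Ent_\mu f$.
\item Each of $\Ent_\mu f$, $\cD_\mu(f)$, $\cE_\mu(f)$ is an infimum of integrals of nonnegative functions against $\mu$, and so is concave in $\mu$. For the same reason, reweighting $\mu$ by a function $w>0$ multiplies the $\AT$ constant by at most $\max w/\min w$ (Holley--Stroock).
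\item Product measures satisfy $\AT(1)$. For one spin in field $y$, the two-point log-Sobolev inequality gives $\Ent f\le2(1+|y|)\Var\sqrt f$.
\end{enumerate}

\subsection{Random matrices}

The next fact is a special case of \cite[Theorem 2.6]{BvH24}, combined with Gaussian concentration.

\begin{fact}\label{fact:bvh}
Let $X$ be symmetric with independent centered entries, bounded by $R$ and of variance at most $1/N$. Let $X'$ be the Gaussian matrix with the same variances. For any deterministic symmetric $D$ and $s>0$, with probability at least $1-3Ne^{-s}$,
\[
|\lambda_{\max}(D+X)-\E\lambda_{\max}(D+X')|\le C\big(\sqrt{s/N}+R^{1/3}s^{2/3}+Rs\big),
\]
where $C$ is universal.
\end{fact}

By Gaussian concentration it follows that $\|J(\psi)\|\le3\|\psi\|_{L^2}$ is overwhelming whenever $\psi$ is a centered bounded Lipschitz function of $g$.

We need two estimates that are uniform over diagonal matrices. Both are proved in Appendix~\ref{app:matrix}. For $w\in[0,1]^N$ and $\theta\in[0,1]$, put $v=w^2$, $W=\diag(w)$ and
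\begin{gather*}
\widehat K=I+W(\theta^2\beta^2\bar v-\theta J)W,\qquad G=W\widehat K^{-1}W,\\
\omega_1=\Tr G-N\bar v,\qquad \omega_2=\Tr(JG)-\theta\beta^2N\bar v^2 .
\end{gather*}

\begin{lemma}\label{lem:trace}
Let $J$ have regular or Gaussian disorder.
\begin{enumerate}[label=(\alph*),nosep]
\item For deterministic $w$, with probability $1-o(1)$ uniformly in $w$, we have $\widehat K\succeq\gamma_*:=(1-\beta)^2/10$ for all $\theta$.
\item For each $\gamma>0$ there is $\Lambda$ such that the following is overwhelming. At every $(w,\theta)$ with $\widehat K\succeq\gamma$, we have $\|\nabla_w\omega_l\|\le\Lambda$ and $|\omega_l|\le\Lambda\sqrt N$ for $l=1,2$.
\end{enumerate}
\end{lemma}

A \emph{word of degree $k$} is a product $D_0JD_1\cdots JD_k$ with diagonal $D_l$ of norm at most $1$. Its \emph{free value} is a sum over the noncrossing pairings of its $J$'s. Each pairing is evaluated by repeatedly replacing an adjacent pair $JDJ$ by $\beta^2\tr D$, and finally applying $\tr$.

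\begin{lemma}\label{lem:words}
For regular disorder there is an overwhelming event on which, for each fixed $k$, the normalized trace of every word of degree $k$ is within a uniform $o(1)$ of its free value.
\end{lemma}

For $V=W^2$ invertible, $M\succeq-5$ and $0<\gamma\le1$, we will use
\begin{equation}\label{eq:normalize}
V^{-1}+M\succeq\gamma\ \Rightarrow\ I+WMW\succeq\gamma/6,\qquad I+WMW\succeq\gamma\ \Rightarrow\ V^{-1}+M\succeq\gamma .
\end{equation}
For the first, take a convex combination of the lower bounds $\gamma V$ and $I-5V$.

\subsection{Stochastic localization and stability}

Suppose $\|J\|\le3$ and fix $T\ge1$. Put $(\theta_t,A_t)=(1,I)$ for $t\le T$, and $(\theta_t,A_t)=(T+1-t,\,J+4)$ for $T<t\le T+1$. Thus $I\preceq A_t\preceq7$. The process \emph{started at $(t_0,y)$} draws $x\sim\mu=\mu_{\theta_{t_0}J,y}$ and an independent Brownian motion $B$, and observes
\[
Y_t=y+\int_{t_0}^t\big(A_sx\,ds+A_s^{1/2}dB_s\big).
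\]
By Bayes' rule the posterior is $\mu_t=\mu_{\theta_tJ,Y_t}$, which is a product measure at time $T+1$. In the observation filtration, $dY_t=A_t\bary(\mu_t)\,dt+A_t^{1/2}d\widetilde B_t$ for a Brownian motion $\widetilde B$.

Let $\bP$ be the law of the path. For a probability density $f$, let $\bQ$ be its law when $x\sim f\mu$, and let $\nu_t\propto f\mu_t$ be the corresponding posterior. Up to time $t$ we have $d\bQ/d\bP=\mu_t(f)$. For stopping times $\tau$, the chain rule and Girsanov's theorem give
\begin{equation}\label{eq:entropy}
\Ent_\mu f-\E\Ent_{\mu_\tau}f=\KL(\bQ_\tau\|\bP_\tau)=\frac12\E_\bQ\int_{t_0}^\tau\big\|A_t^{1/2}(\bary\nu_t-\bary\mu_t)\big\|^2dt .
\end{equation}

For $m\in(-1,1)^N$ write $v=1-m^2$, $V=\diag(v)$ and $b=b(m)=\beta^2\bar v$. The TAP map and its Jacobian, the TAP Hessian, are
\[
\Psi_\theta(m)=\atanh m-\theta Jm+\theta^2b\,m,\qquad K_\theta(m)=V^{-1}-\theta J+\theta^2b-\frac{2\theta^2\beta^2}Nmm^\top .
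\]
We omit $\theta$ when it equals $1$.

\begin{definition}
The pair $(\theta,y)$ is \emph{$(\rho,\gamma)$-stable} if $K_\theta(m)\succeq\gamma$ whenever $\|\Psi_\theta(m)-y\|<\rho\sqrt N$. Let $p_\rho(t,y)$ be the probability that, for the process started at $(t,y)$, some $(\theta_s,Y_s)$ with $t\le s\le T+1$ is not $(\rho,\gamma)$-stable. The matrix $J$ is \emph{$(T,\rho,\gamma,c_0)$-stable} if $\|J\|\le3$ and $p_\rho(0,0)\le e^{-c_0N}$.
\end{definition}

The stable pairs form a closed set. Moving $y$ by at most $a\sqrt N$ turns $(\rho,\gamma)$-stability into $(\rho-a,\gamma)$-stability.

\begin{lemma}\label{lem:root}
If $(\theta,y)$ is $(\rho,\gamma)$-stable and $\|y'-y\|<\rho\sqrt N$, then $\Psi_\theta(r)=y'$ has a unique solution $r(\theta,y')$. It is locally smooth in $(\theta,y')$, with $\nabla_{y'}r=K_\theta(r)^{-1}$. For all $m$,
\[
\|m-r(\theta,y)\|\le\max(1/\gamma,2/\rho)\,\|\Psi_\theta(m)-y\| .
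\]
\end{lemma}
\begin{proof}
In the variable $z=\atanh m$, the map $\Psi_\theta$ is the identity plus a bounded map, so it is proper of degree one. All preimages of $y'$ have positive Jacobian, so there is exactly one. Properness and the implicit function theorem give smoothness. The inverse is $1/\gamma$-Lipschitz on the ball. If $\Psi_\theta(m)$ is outside the ball, use $\|m-r\|\le2\sqrt N$.
\end{proof}

The two main steps follow. In both, the order of the quantifiers is essential.

\begin{theorem}\label{th:stable}
Let $\xi$ have mean $0$ and variance $1$. There are $T\ge1$ and $\rho,\gamma,c_0,\delta_*\in(0,1)$, depending only on $\beta$ and $\xi$, such that for every regular $\xi'$ with $\|\xi'-\xi\|_{L^2}\le\delta_*$, the event that $J(\xi')$ is $(T,\rho,\gamma,c_0)$-stable is overwhelming.
\end{theorem}

\begin{theorem}\label{th:criterion}
Given $T\ge1$ and $\rho,\gamma,c_0\in(0,1)$, there is $\eps_0\in(0,1)$ with the following property. For every regular $\xi'$ there are a constant $C$ and an overwhelming event on which, if $J=J(\xi')$ is $(T,\rho,\gamma,c_0)$-stable, then $\mu_{J+E,h}$ satisfies $\AT(C)$ for all symmetric $E$ with $\|E\|\le\eps_0$ and all $\|h\|\le\eps_0\sqrt N$.
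\end{theorem}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:at}, and of (a)$\Rightarrow$(b) in Theorem~\ref{th:sharp}]
Assume (a). Take the constants of Theorem~\ref{th:stable}, and then $\eps_0$ from Theorem~\ref{th:criterion}. Only now choose a regular $\xi'$ with $\|\xi'-\xi\|_{L^2}\le\delta:=\min(\delta_*,\eps_0/10)$. The entries of $X=J(\xi)-J(\xi')$ are centered, have variance at most $\delta^2/N$, and satisfy $\bP(|X_{ik}|>s)\le CN^{-2}s^{-4}$. Split $X=X_1+X_2+X_3$ according to whether the modulus of an entry lies in $[0,N^{-1/20}]$, $(N^{-1/20},\delta]$ or $(\delta,\infty)$.

The tail bound gives $\|\E X_1\|=o(1)$. Fact~\ref{fact:bvh} with $s=\log^2N$ then gives $\|X_1\|\le3\delta$, except with probability $N^{-\omega(1)}$. The probability that some row of $X_2$ has two nonzero entries is $O(N^3\cdot N^{-18/5})$, and otherwise $\|X_2\|\le\delta$. So with probability $1-o(1)$, the conclusion of Theorem~\ref{th:at} holds for $J(\xi)-X_3$, with $\eps=\eps_0/2$.

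If $t^4\bP(|\xi|>t)\to0$, then $X_3=0$ with probability $1-o(1)$. If all moments are finite, then $X_2=X_3=0$ with probability $1-N^{-\omega(1)}$. This proves Theorem~\ref{th:at}, and (G1) gives Theorem~\ref{th:main}. Under (a) alone, $\E\sum_{i<k}|(X_3)_{ik}|\le C\delta^{-3}$, so (G3) gives (b).
\end{proof}

\section{Warmup: The Gaussian planted model}\label{sec:gauss}

For a field $y$, define a residual with bounded coordinates:
\[
\res_J(m)=N^{-1/2}\|m-\widetilde m\|,\qquad \widetilde m=\tanh\big(Jm+y-b(m)m\big).
\]
The map $m\mapsto b(m)m$ is $2$-Lipschitz. Hence, if $\|J\|\le3$,
\begin{equation}\label{eq:res}
\sqrt N\res_J(m)\le\|\Psi(m)-y\|,\qquad \|\Psi(\widetilde m)-y\|\le5\sqrt N\res_J(m).
\end{equation}
In this section $j=\beta^2$, $J=X+j\one\one^\top/N$ and $y=t\one+\sqrt t\,g$. Here $X$ is a GOE matrix with variances $j/N$ off the diagonal and $2j/N$ on it, and $g\sim\cN(0,I)$ is independent of $X$.

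\begin{proposition}\label{prop:gauss}
For each $T$ there are $\rho_0,\gamma_0\in(0,1)$ such that for each $t\in[0,T]$, with probability $1-o(1)$, we have $K\succeq\gamma_0$ on the convex hull of $\{m\in(-1,1)^N:\res_J(m)\le\rho_0\}$.
\end{proposition}

Fix $t$; constants in the next three lemmas may depend on it. For $z\in\R^N$ write $m=\tanh z$, $q=\|m\|^2/N$ and $\Phi(z)=\Psi(m)-y$. Let $\varphi_\eta$ be the density of $\cN(0,\eta^2I)$. We count approximate solutions with the random measure
\[
\cI(dz)=\varphi_\eta(\Phi(z))\,e^{Nb^2/(2j)}\,dz .
\]

\begin{lemma}\label{lem:volume}
There is $C$ such that for each small $\eta>0$, with probability $1-o(1)$, the following holds. If $\|\Phi(z_0)\|\le\eta^2\sqrt N$, the ball of radius $2\eta^{3/4}\sqrt N$ about $z_0$ has $\cI$-mass at least $e^{-C\sqrt\eta N}$.
\end{lemma}
\begin{proof}
Let $L=\nabla\Phi(z_0)$ and $Q=(L^\top L+\sqrt\eta)^{-1/2}$. Substitute $z=z_0+\Delta$ with $\Delta=\eta Qu$. On a set of $u$ of standard Gaussian measure at least $1/2$, we have $\|u\|\le2\sqrt N$ and $\|\Delta\|_4^4\le12\eta^3N$. The Taylor remainder of $\Phi$ is $O(\|\Delta\|_4^2)$ and $\|LQ\|\le1$, so there $\|\Phi(z)\|\le\eta\|u\|+C\eta^{3/2}\sqrt N$. The mass of the ball is therefore at least $\det Q\cdot e^{Nb^2/(2j)-C\sqrt\eta N}$, with $b$ evaluated at $z_0$.

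The matrix $L$ differs from $L_0=I+(b-X)V$ by a bounded matrix of rank at most two. It remains to show, uniformly in $v\in[0,1]^N$, that
\begin{equation}\label{eq:det}
\log\det(L_0^\top L_0+\sqrt\eta)\le Nb^2/j+C\sqrt\eta N .
\end{equation}
Fix $v$ and discard the diagonal of $X$, which has norm $o(1)$ in probability. By Lemma~\ref{lem:trace} for this matrix, with probability $1-o(1)$,
\[
\frac d{d\theta}\log\det\widehat K=2\theta j\bar v\Tr G-\Tr(XG)=\theta jN\bar v^2+O(\sqrt N)\qquad(0\le\theta\le1).
\]
At $\theta=1$ we get $\det L_0=\det\widehat K=e^{Nb^2/(2j)+o(N)}$, and $L_0^{-1}=I-(b-X)G$ is bounded. This gives \eqref{eq:det} for fixed $v$. After projecting $X$ onto $\{\|X\|\le3\}$, the left side of \eqref{eq:det} is a $C_\eta$-Lipschitz function of standard Gaussians. Deviations of size $\sqrt\eta N$ thus have probability $e^{-c_\eta N^2}$. A union bound over an $\ell^\infty$ net of $e^{O_\eta(N)}$ vectors $v$ finishes the proof.
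\end{proof}

Put $\beta'=(1+\beta)/2$ and $t'=t+\eta^2$, and associate to $z$ the quantities
\[
d=t+j\bar m,\quad s=t'+jq,\quad \zeta=z-d\one,\quad \lambda=\frac{j(\langle m,\zeta\rangle/N-s\bar v)}{s+jq},\quad k=\frac{s+jq}{2sj}.
\]
For $t>0$, call $z$ \emph{$\eps$-typical} if $|\lambda|\le\eps$ and there is $s_*\in[t,t+1]$ such that $|d-s_*|,|s-s_*|\le\eps$ and the empirical law of $z$ is within $\eps$ of $\cN(s_*,s_*)$ in the $W_2$ distance. For $t=0$, call $z$ $\eps$-typical if $q<\eps$.

\begin{lemma}\label{lem:first}
Fix $C_0$ and a small $\eps>0$, and restrict $\cI$ to $\|z\|\le C_0\sqrt N$. There is $c>0$ such that for all small $\eta$,
\[
\E\big[\cI(z\text{ not $\eps$-typical});\ \|X\|\le2\beta'\big]\le e^{-cN}.
\]
If $t>0$, then also $\E\,\cI(z\text{ $\eps$-typical})\le CN^3$.
\end{lemma}
\begin{proof}
The vector $Xm+\sqrt{t'}g$ has covariance $\Sigma=s+jmm^\top/N$, and $\E\varphi_\eta(\Phi(z))$ is its density at $\zeta+bm$. One checks that $\Sigma^{-1}(\zeta+bm)=\alpha:=(\zeta-\lambda m)/s$, and that
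\[
\frac{Nb^2}{2j}-\frac12\langle\zeta+bm,\alpha\rangle=Nk\lambda^2-\frac{\|\zeta\|^2}{2s}.
\]
Let $p$ be the density of $\cN(d,s)$. Since $\det\Sigma\ge s^N$, we get $\E\,\cI(dz)\le e^{Nk\lambda^2}\prod_ip(z_i)\,dz$.

Weighting by $\varphi_\eta(\Phi(z))$ gives $X$ its law $\bP_z$ conditioned on $Xm+\sqrt{t'}g=\zeta+bm$. Gaussian regression gives
\begin{equation}\label{eq:condmean}
\E_zX=j(m\alpha^\top+\alpha m^\top)/N .
\end{equation}
It also shows that $\langle m,Xm\rangle/\|m\|^2$ has mean $2(\lambda+b)$ and variance $2jt'/(N(s+jq))\le1/(kN)$. Let $\lambda'$ be the point of $[-\beta'-b,\beta'-b]$ nearest to $\lambda$. Then $\bP_z(\|X\|\le2\beta')\le e^{-2Nk(\lambda-\lambda')^2}$. Using $\langle m,\zeta\rangle/(Ns)=2k\lambda+\bar v$, we find
\[
e^{Nk\lambda^2-2Nk(\lambda-\lambda')^2}\prod_ip(z_i)=e^{-N[\lambda'\bar v+\lambda'^2/(2j)+k(\lambda-\lambda')^2]}\prod_ip(z_i-\lambda'm_i).
\]
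On the other hand, $\lambda'\le\beta'-b$ and $b=j\bar v<\beta'$, so
\[
\frac1N\sum_i\log(1-\lambda'v_i)\ge-\lambda'\bar v-\frac{\lambda'^2\bar v}{2(1-\beta'+b)}\ge-\lambda'\bar v-\frac{\lambda'^2}{2j(2-\beta')}.
\]
Together these give
\begin{equation}\label{eq:pointwise}
\E\big[\cI(dz);\ \|X\|\le2\beta'\big]\le e^{-c\lambda^2N}\prod_i\pi(z_i)\,dz,\qquad \pi(u)=p(u-\lambda'\tanh u)(1-\lambda'\sech^2u).
\end{equation}
For fixed $(d,s,\lambda')$, a change of variables shows that $\pi$ is a probability density. When $|\lambda|\le\eps$ we have $\lambda'=\lambda$, and the restriction on $\|X\|$ was not used.

If $t>0$, or if $t=0$ and $q\ge\eps$, the parameters $(d,s,\lambda')$ lie in a compact set with $s$ bounded below independently of $\eta$. Rounding them to a grid of mesh $1/N$ changes the product in \eqref{eq:pointwise} by a bounded factor. So the product is dominated by a constant times a sum of $O(N^3)$ product probability measures, which proves the second claim. Under each of these, the empirical law is $W_2$-close to $\pi$ except with exponentially small probability. Thus, outside a set of mass $e^{-cN}$, $\lambda$ is as small as we wish and the empirical law is as close as we wish to $\cN(d,s)$. By compactness, for small $\eta$ the pair $(d,s)$ is then near a solution of
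\[
d=t+j\,\E\tanh Z,\qquad s=t+j\,\E\tanh^2Z,\qquad Z\sim\cN(d,s).
\]

The function $d\mapsto\E\tanh Z$ is odd, increasing and $1$-Lipschitz. Hence a solution has $d\ge0$, with $d=0$ if $t=0$. The function $d\mapsto\E(\tanh Z-\tanh^2Z)$ vanishes at $d=s$. For $d\ge0$ its derivative is $\E[\sech^2Z\,(1-2\tanh Z)]\le1$. Subtracting the two equations and using $j<1$ forces $d=s$. For $t>0$ this is typicality. For $t=0$ it contradicts $s\ge j\eps$.
\end{proof}

\begin{lemma}\label{lem:hessian}
Let $t>0$. There are $\gamma,\kappa,\eps,c>0$ such that for all small $\eta$ and all $\eps$-typical $z$, with $\bP_z$-probability at least $1-e^{-cN}$, we have $K(m')\succeq\gamma$ for all $m'\in(-1,1)^N$ with $\|m'-m\|\le2\kappa\sqrt N$.
\end{lemma}
\begin{proof}
Let $e=m/\|m\|$ and $P=I-ee^\top$. Under $\bP_z$, the block $PXP$ keeps its law. The vector $PXe$ is independent of it with covariance $jt'P/(sN)$, and $\langle e,Xe\rangle$ has variance $O(1/N)$. For a unit vector $u$ write $\varrho=\langle u,e\rangle$ and $u_f=\langle u,f\rangle/\sqrt N$. We bound $\E_z\sup_{u,m'}[-\langle u,K(m')u\rangle]$.

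By Sudakov--Fernique, $\langle Pu,XPu\rangle$ may be replaced by $2\beta\|Pu\|\langle g_1,Pu\rangle/\sqrt N$ with $g_1\sim\cN(0,I)$. Up to $o(1)$, the centered part of $\langle u,Xu\rangle$ becomes
\[
2\beta\sqrt{1-\varrho^2}\,u_{g_1}+2\beta\varrho\sqrt{t'/s}\,u_{g_2}\le b'\Big(1-\frac{ju_m^2}s\Big)+\frac j{b'}\big(u_{g_1}^2+u_{g_2}^2\big),
\]
where $g_2$ is an independent copy of $g_1$ and $b'>0$ is arbitrary. Take $b'=b+\beta\gamma'$ for a small $\gamma'\in(0,1-\beta)$. By \eqref{eq:condmean}, the expected supremum is at most
\begin{equation}\label{eq:sf}
-(1-\beta)\gamma'+O(\eps+\kappa)+o(1)+\E\sup_{u,m'}\Big[j\mathcal Q(u)-\sum_i\Big(\frac1{v_i'}-\gamma'\Big)u_i^2\Big],
\end{equation}
where $\mathcal Q(u)=u_\one^2+(2-b'/s)u_m^2+2u_mu_{\zeta/s}+(u_{g_1}^2+u_{g_2}^2)/b'$.

Whether the bracket is negative definite depends only on $\mathcal Q$ and on the Gram matrix of $(\one,m,\zeta/s,g_1,g_2)/\sqrt N$ with weights $v'_i/(1-\gamma'v'_i)$. The weights are bounded and the vectors are uniformly square integrable. So as $N\to\infty$ and $\eps,\kappa\to0$, this Gram matrix approaches its value under $z_i\sim\cN(s_*,s_*)$ and $m'=m$, uniformly in $m'$. In that limit $g_1$ and $g_2$ are orthogonal to each other and to the rest. Their blocks are strictly negative because
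\[
j\,\E\frac v{1-\gamma'v}\le b+\frac{j\gamma'}{1-\gamma'}<b' .
\]

For the remaining block, by continuity it suffices to check strict negativity at $\gamma'=0$. Let $A=\E v$ and $B=\E vm=\E vm^2\ge0$; the equality holds because $z\sim\cN(s,s)$. Gaussian integration by parts gives the Gram matrix $\Gamma$, which we display with the matrix $M$ of the form:
\[
\Gamma=\begin{pmatrix}A&B&-2B\\B&B&A-3B\\-2B&A-3B&A/s-2A+6B\end{pmatrix},\qquad M=j\begin{pmatrix}1&0&0\\0&2-jA/s&1\\0&1&0\end{pmatrix}.
\]
By the inertia formula for Schur complements, $\Gamma^{1/2}M\Gamma^{1/2}\prec I$ if and only if $M^{-1}-\Gamma$ has the signature $(+,+,-)$ of $M^{-1}$. With $D=1/j-A>0$,
\[
M^{-1}-\Gamma=\begin{pmatrix}D&-B&2B\\-B&-B&D+3B\\2B&D+3B&-2(D+3B)\end{pmatrix}.
\]
This matrix has a positive diagonal entry and determinant $-(D+B)^2(D+2B)<0$, so it has that signature.

Choosing $\gamma'$ and then $\eps,\kappa$ small makes \eqref{eq:sf} at most $-(1-\beta)\gamma'/2$. Conditioning only decreases the covariance of $X$, so Gaussian concentration gives the lemma with $\gamma=(1-\beta)\gamma'/4$.
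\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Fix $t$. We claim that for some $\rho,\kappa,\gamma>0$, with probability $1-o(1)$, we have $K\succeq\gamma$ within distance $\kappa\sqrt N$ of every $m$ with $\|\Psi(m)-y\|<\rho\sqrt N$. We may assume $\|X\|\le2\beta'$ and $\|y\|=O(\sqrt N)$, so such $m$ have $\|\atanh m\|=O(\sqrt N)$.

Let $t>0$. By Lemmas~\ref{lem:first} and~\ref{lem:hessian} and Markov's inequality, with probability $1-o(1)$ the $z$ with $\|z\|\le C_0\sqrt N$ that violate the conclusion of Lemma~\ref{lem:hessian} have $\cI$-mass at most $e^{-cN}$. Here $c$ does not depend on $\eta$. For small $\eta$ and $\rho=\eta^2$, a counterexample to the claim would contradict Lemma~\ref{lem:volume}.

For $t=0$, the same comparison shows that all approximate solutions have $q\le2\eps$. Now $K\succeq1+j-3q-\lambda_{\max}(J)$, and $\lambda_{\max}(J)\to2\beta$ because the spike is subcritical \cite{Mai07}. The claim follows for small $\eps,\kappa$.

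The claim makes $y$ stable. By \eqref{eq:res} and Lemma~\ref{lem:root}, for small $\rho_0$ the set $\{\res_J\le\rho_0\}$ lies within $\kappa\sqrt N$ of $r(1,y)$. This proves the proposition at $t$. Replacing $t$ by a nearby value changes $\res_J$ by a uniformly small amount, so compactness of $[0,T]$ gives uniform constants.
\end{proof}

\section{Lower bounds for the TAP Hessian with general disorder}\label{sec:stable}

We prove Theorem~\ref{th:stable}. Write $J=J(\xi')$. The named constants below do not depend on $\xi'$. The threshold for $N$, the terms that vanish with $N$, and the rates of the overwhelming events for the disorder may depend on it.

\subsection{The case when $t>T$}

Fix a regular variable within $10^{-3}$ of $\xi$. By Hoeffding's inequality and a union bound over sets and nets, there is $s_1>0$ such that, overwhelmingly, all principal submatrices of its matrix of size at most $s_1N$ have norm at most $1/20$. So for every regular variable within $10^{-3}$ of $\xi$, the following is overwhelming:
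\begin{equation}\label{eq:norms}
\|J\|\le3,\qquad \|J_S\|\le1/10\quad\text{whenever }|S|\le s_1N .
\end{equation}

Assume \eqref{eq:norms}. Except with probability $e^{-cN}$, we have $\|Y_t-Tx\|\le C\sqrt{TN}$ throughout $[T,T+1]$, with universal $c,C$. If $\|\Psi_{\theta_t}(m)-Y_t\|<\sqrt N$, then $\|\atanh m-Tx\|\le C\sqrt{TN}$. Hence $S=\{i:|\atanh m_i|\le T/2\}$ has size at most $CN/T$. For large $T$, the matrix $M=\theta J+2\theta^2\beta^2mm^\top/N$ satisfies $\|M\|\le5$ and $\|M_S\|\le1/4$, and so
\[
\langle u,Mu\rangle\le\tfrac12\|u_S\|^2+105\|u_{S^c}\|^2 .
\]
Since $1/v_i\ge\cosh^2(T/2)\ge106$ off $S$, we get $K_{\theta_t}(m)\succeq1/2$. Fix such a $T$. The path is then $(1,1/2)$-stable on $[T,T+1]$ except with probability $e^{-cN}$.

\subsection{Planting}

Take $\rho_0,\gamma_0$ from Proposition~\ref{prop:gauss} and set
\[
\gamma_1=\gamma_0/48,\quad\gamma_2=\gamma_1^2/100,\quad\gamma=\gamma_2/4,\quad\delta=\min(\gamma,\rho_0/8),\quad\delta_*=\delta/6 .
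\]
Fix a regular \emph{reference} variable $\xi^0$ within $\delta_*$ of $\xi$. Let $J^0=J(\xi^0)$, and let $K^0$ be its TAP Hessian. The concentration estimates below are applied to $J^0$, which is why their rates do not depend on $\xi'$. Let $\Omega$ be the overwhelming event that $J$ and $J^0$ satisfy \eqref{eq:norms}, that $\|J-J^0\|\le\delta$, and that $J^0$ satisfies Lemma~\ref{lem:trace}(b) with parameter $\gamma_1/2$.

For $x\in\{\pm1\}^N$, let $\bP_x$ be the disorder law tilted by $e^{\langle x,Jx\rangle/2}$, together with $Y_t=tx+B_t$. Distinct edges remain independent. Conjugation by $\diag(x)$ preserves $\Omega$ and stability, and turns $Y_t$ into $y=t\one+\sqrt t\,g$. After conjugation, the entries of $J^0$ are bounded by $\|\xi^0\|_\infty/\sqrt N$ and satisfy
\begin{equation}\label{eq:moments}
\E_xJ^0_{ik}=\frac{\beta^2\,\E[\xi^0\xi']}N+O(N^{-3/2}),\qquad\Var_xJ^0_{ik}=\frac{\beta^2}N+O(N^{-3/2}),
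\end{equation}
where $1-\delta/2\le\E[\xi^0\xi']\le1$.

\begin{proposition}\label{prop:planted}
There are $\rho,c_1>0$, independent of $\xi'$, such that for each $t\in[0,T]$, all large $N$ and all $x$,
\[
\bP_x\big(\Omega\cap\{Y_t\text{ is not $(2\rho,\gamma)$-stable}\}\big)\le e^{-c_1N}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
On the cells of a fine fixed grid in $[0,T]$, the path moves by at most $\rho\sqrt N$, except with exponentially small probability. After decreasing $c_1$, the proposition therefore holds for $(\rho,\gamma)$-stability at all $t\le T$ simultaneously.

Let $Z$ be the partition function of $\mu_{J,0}$. For bounded disorder and $\beta<1$, we have $N^{-1}\E\log Z\to\log2+\beta^2/4$ \cite{ALR87,CH06}. By bounded differences, the event $\Omega'=\{Z\ge2^Ne^{\beta^2N/4-c_1N/4}\}$ is overwhelming. Also $\E e^{\langle x,Jx\rangle/2}=e^{\beta^2N/4+O(\sqrt N)}$ uniformly in $x$. Summing over $x$,
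\[
\E\big[\one_{\Omega\cap\Omega'}\,\bP(\text{some $Y_t$, $t\le T$, is not $(\rho,\gamma)$-stable}\mid J)\big]\le e^{c_1N/4+O(\sqrt N)}e^{-c_1N}.
\]
Markov's inequality and the case $t>T$ finish the proof.
\end{proof}

\subsection{Delocalized directions}

Fix $t\le T$ and work under $\bP_x$ after conjugation.

\begin{lemma}\label{lem:deloc}
For each $\eta>0$ there is $c>0$, independent of $\xi'$ and $t$, such that with probability at least $1-e^{-cN}$,
\begin{equation}\label{eq:deloc}
\langle u,K^0(m)u\rangle\ge\tfrac12\gamma_0\|u\|^2-\eta N\qquad\text{for all }u\in[-1,1]^N
\end{equation}
at every $m$ on a segment whose endpoints satisfy $\res_{J^0}\le\rho_0/4$.
\end{lemma}
\begin{proof}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\rho_0^2/16]$ and to $6$ on $[\rho_0^2/4,\infty)$. Let $\cV$ be the positive part of
\[
\sup\Big\{\tfrac12\gamma_0\|u\|^2-\langle u,K^0(m)u\rangle-N\chi(\res_{J^0}(m')^2)-N\chi(\res_{J^0}(m'')^2)\Big\},
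\]
over $u\in[-1,1]^N$, $m',m''\in(-1,1)^N$ and $m\in[m',m'']$. We must show that $\cV\le\eta N$.

First replace the entries of $J^0$ by Gaussians with the leading means and variances in \eqref{eq:moments}. With probability $1-o(1)$, the result has norm at most $3$ and is within $\delta$ of the matrix in Proposition~\ref{prop:gauss}. In that case $\cV=0$: either both residuals are at most $\rho_0/2$ and the proposition applies, or the penalty $6N$ exceeds the other terms. As $\cV\le(\|J^0\|+2)N$ always, we get $\E\cV=o(N)$ for Gaussian entries.

The part of the objective that depends on $J^0$ is $\langle u,J^0u\rangle$ minus the two penalties. Its first three derivatives in any one entry are bounded by a constant. Rounding $(u,m',m'')$ in this part to an $\ell^\infty$ grid of mesh $\kappa$ costs $O((1+\|J^0\|)\kappa N)$. On each grid cell, replace the other part by its supremum, which is deterministic. Then replace the maximum of zero and the resulting $(C/\kappa)^{3N}$ functions $F_l$ by $L^{-1}\log(1+\sum_le^{LF_l})$. This costs $O(N\log(C/\kappa)/L)$.

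The new function has three derivatives in each entry bounded by $C_L$. By \eqref{eq:moments} and Taylor's formula, exchanging one entry for its Gaussian counterpart changes the expectation by $O_L(N^{-3/2})$. The total change is $O_L(\sqrt N)$. Letting $N\to\infty$, then $L\to\infty$, then $\kappa\to0$ gives $\E_x\cV=o(N)$.

Finally, one entry of $J^0$ changes $\cV$ by at most $C\|\xi^0\|_\infty/\sqrt N$, and $\cV$ is $C\sqrt N$-Lipschitz in $g$. Bounded differences and Gaussian concentration give the claim.
\end{proof}

On $\Omega$ and the event of the lemma, approximate solutions for $J$ are close to one another. Precisely, for $\sigma\le\rho_0/40$,
\begin{equation}\label{eq:diam}
\res_J(m),\ \res_J(m')\le\sigma\quad\Longrightarrow\quad\|m-m'\|\le C(\sigma+\sqrt\eta)\sqrt N,
\end{equation}
with $C=C(\gamma_0)$. Indeed, by \eqref{eq:res} the points $\widetilde m,\widetilde m'$ have $\res_{J^0}\le5\sigma+\delta\le\rho_0/4$. Put $\Delta=\widetilde m-\widetilde m'$ and integrate \eqref{eq:deloc} along their segment with $u=\Delta/2$. This gives
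\[
10\sigma\sqrt N\|\Delta\|\ge\langle\Psi(\widetilde m)-\Psi(\widetilde m'),\Delta\rangle\ge(\gamma_0/2-\delta)\|\Delta\|^2-4\eta N,
\]
which implies \eqref{eq:diam}.

\subsection{Localized directions}

\begin{lemma}\label{lem:delete}
If $\|J^0\|\le3$ and \eqref{eq:deloc} holds at $m$, there is a set $S$ with $|S|\le C\eta^{1/3}N/\gamma_0$ and $K^0(m)_{S^c}\succeq\gamma_0/4$.
\end{lemma}
\begin{proof}
Maximize $\Tr\Sigma$ over $\Sigma\succeq0$ with all $\Sigma_{ii}\le1$ and $\langle\gamma_0/4-K^0,\Sigma\rangle\ge0$. Let $S=\{i:\Sigma_{ii}=1\}$. If a nonzero $u$ supported off $S$ had $\langle u,K^0u\rangle\le\gamma_0\|u\|^2/4$, we could add a small multiple of $uu^\top$ to $\Sigma$. So $K^0_{S^c}\succeq\gamma_0/4$.

To bound $|S|$, draw $u\sim\cN(0,\Sigma)$ and clip its coordinates to $[-R,R]$ to get $u'$. Then $\E\|u-u'\|^2\le3N/R^2$. The matrix $\gamma_0/2-K^0$ is $-V^{-1}$ plus a bounded matrix, and clipping only increases the form of $-V^{-1}$. Applying \eqref{eq:deloc} to $u'/R$,
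\[
\tfrac14\gamma_0|S|\le\tfrac14\gamma_0\Tr\Sigma\le\E\langle u,(\gamma_0/2-K^0)u\rangle\le R^2\eta N+CN/R .
\]
Take $R=\eta^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planted}]
Write $\widetilde K(m)=WK^0(m)W$ with $W=V^{1/2}$. This extends continuously to $[-1,1]^N$. Choose $\alpha=\alpha(\gamma_2)$ so that, when $\|J^0\|\le3$, moving $m$ by $\alpha$ in $\ell^\infty$ moves $\widetilde K$ by at most $\gamma_2/2$. We will take $s\le s_1$ and $\rho$ small, and then $\eta$ so small that Lemma~\ref{lem:delete} gives $|S|\le sN$.

\emph{A small family of candidates.} For $|S|\le sN$, let $J^S$ be $J$ with the rows and columns in $S$ set to zero. By Brouwer's theorem $\res_{J^S}$ has a zero; let $m^S$ be the lexicographically first. If $\|J\|\le3$, then $\res_J(m^S)\le5\sqrt s$. Let
\[
\mathcal F_S=\big\{\widehat m\in[-1,1]^N\cap(m^S+\alpha\mathbb Z^N):\ \|\widehat m-m^S\|\le\kappa\sqrt N\big\},\qquad\kappa=C(2\rho+5\sqrt s+\sqrt\eta),
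\]
with $C$ as in \eqref{eq:diam}. Its members differ from $m^S$ in at most $\kappa^2N/\alpha^2$ coordinates. So $N^{-1}\log|\mathcal F_S|$ is as small as we wish when $\kappa$ is small.

\emph{Concentration for the deleted rows.} Condition on $y$ and on the edges inside $S^c$. This determines $\mathcal F_S$ and the matrices $\widetilde K(\widehat m)_{S^c}$, and does not change the law of $B=J^0_{S^c,S}$. For $\widehat m\in\mathcal F_S$ with $\widetilde K(\widehat m)_{S^c}\succeq\gamma_1$, put $G'=W_{S^c}(\widetilde K(\widehat m)_{S^c})^{-1}W_{S^c}$. For a unit vector $u$, the coordinates of $Bu$ are independent and $O(\|\xi^0\|_\infty/\sqrt N)$-subgaussian, with variances $(1+o(1))\beta^2/N$. Also $\|\E B\|\le2\sqrt s$. For small $s$, Hanson--Wright and a net give
\begin{equation}\label{eq:hw}
\big\|B^\top G'B-\beta^2N^{-1}\Tr G'\big\|\le1/10,
\end{equation}
except with probability $2\cdot9^{sN}e^{-cN}$. Here $c$ depends only on $\gamma_1$ and $\|\xi^0\|_\infty$. For small $s,\rho,\eta$, a union bound gives \eqref{eq:hw} for all these $S$ and $\widehat m$, except with probability $e^{-cN/2}$.

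\emph{Restoring the rows.} Work on this event, on $\Omega$, and on the event of Lemma~\ref{lem:deloc}. Suppose $\|\Psi(m)-y\|<2\rho\sqrt N$. Then $\res_{J^0}(m)\le2\rho+\delta\le\rho_0/4$. Lemma~\ref{lem:delete} and \eqref{eq:normalize} give $S$ with $\widetilde K(m)_{S^c}\succeq2\gamma_1$. By \eqref{eq:diam}, rounding $m-m^S$ toward zero produces $\widehat m\in\mathcal F_S$ within $\alpha$ of $m$ in $\ell^\infty$. In particular $\widetilde K(\widehat m)_{S^c}\succeq\gamma_1$.

Evaluate $b,V,W$ at $\widehat m$. Apply Lemma~\ref{lem:trace}(b) to $J^0$, with $\theta=1$ and with $w$ set to zero on $S$. On $S^c$, the resulting $\widehat K$ is $\widetilde K(\widehat m)_{S^c}$ plus a positive rank-one matrix plus an error of norm at most $s$. So $\widehat K\succeq\gamma_1/2$, and
\[
\beta^2N^{-1}\Tr G'\le b+O(s/\gamma_1^2)+o(1)\le b+1/10 .
\]
The off-diagonal block of $\widetilde K(\widehat m)$ is $-W_{S^c}BW_S+O(\sqrt s)$. By \eqref{eq:norms} and \eqref{eq:hw}, the Schur complement on $S$ is at least
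\[
I+bV_S-\tfrac1{10}-\big(b+\tfrac15\big)V_S-O(\sqrt s/\gamma_1)\succeq\tfrac12 .
\]
Thus $\widetilde K(\widehat m)$ is positive definite, and block inversion bounds its inverse by $\gamma_1^{-1}+2(1+5/\gamma_1)^2\le1/\gamma_2$. Hence $\widetilde K(m)\succeq\gamma_2/2$. By \eqref{eq:normalize}, $K(m)\succeq\gamma_2/2-\delta\ge\gamma$.
\end{proof}

\section{From stability to tensorization of entropy}\label{sec:entropy}

We prove Theorem~\ref{th:criterion}. Let $J$ be $(T,\rho,\gamma,c_0)$-stable, and suppose it satisfies Lemma~\ref{lem:words} and Lemma~\ref{lem:trace}(b) with parameter $\gamma/6$. From now on $J$ is fixed, and constants $C$ may depend on $\xi'$. Put $a=\min(\rho/4,c_0/8)$.

If $\|y'-y\|\le a\sqrt N$, the Gibbs measures at $y'$ and $y$ have density ratio at most $e^{2aN}$. Paths driven by the same $(x,B)$ differ by the constant $y'-y$. Therefore, for $\rho'>a$,
\begin{equation}\label{eq:shift}
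p_{\rho'-a}(t,y')\le e^{2aN}p_{\rho'}(t,y).
\end{equation}
In particular $p_{\rho-a}(0,h)\le e^{-3c_0N/4}$ for $\|h\|\le a\sqrt N$.

\subsection{The TAP solution approximates the mean}

\begin{lemma}\label{lem:mean}
If $p_{\rho/2}(t_0,y)\le1/N$, then $\|\bary(\mu_{\theta_{t_0}J,y})-r(\theta_{t_0},y)\|\le C$.
\end{lemma}
\begin{proof}
Near a stable pair, let $r=r(\theta_t,y)$ and define the TAP free energy
\[
F_{\mathrm{TAP}}(t,y)=\langle y,r\rangle+\tfrac12\theta_t\langle r,Jr\rangle+\sum_i\mathsf h(r_i)+\tfrac14\theta_t^2\beta^2N\bar v^2 ,
\]
where $\mathsf h(u)$ is the entropy of a spin with mean $u$. Its gradient in $y$ is $r$, and its Hessian is $G_1=K_{\theta_t}(r)^{-1}\preceq1/\gamma$. Put
\[
\omega=\partial_tF_{\mathrm{TAP}}+\tfrac12\Tr(A_tG_1)+\tfrac12\langle r,A_tr\rangle .
\]

We claim that $\|\nabla_y\omega\|\le C$ at stable pairs. With $w=\sqrt{1-r^2}$, we have $\widehat K\succeq\gamma/6$ by \eqref{eq:normalize}. Writing $k_0=2\theta_t^2\beta^2$, the Sherman--Morrison formula gives
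\[
G_1=G+\frac kNGrr^\top G,\qquad k=\frac{k_0}{1-k_0\langle r,Gr\rangle/N}=k_0\Big(1+\frac{k_0}N\langle r,G_1r\rangle\Big)=O(1).
\]
Apart from a constant and the term $k\langle r,GA_tGr\rangle/(2N)$, the function $\omega$ equals $\omega_1/2$ for $t<T$, and $\omega_2/2+2\omega_1$ for $t>T$. The Jacobian of $\atanh r$ is $V^{-1}G_1$, which is bounded because $K_\theta-V^{-1}$ is. So along a unit direction in $y$, the derivatives of $r$ and $w$ are bounded in $\ell^2$, and that of $G$ is bounded in operator norm. This controls the extra term, and Lemma~\ref{lem:trace}(b) controls the others.

Start the process at $(t_0,y)$. Let $\tau$ be its exit time from the $(\rho/2,\gamma)$-stable set, capped at $T+1$. For $t\le\tau$ put $r_t=r(\theta_t,Y_t)$ and $e_t=\bary(\mu_t)-r_t$. By It\^o's formula, the drift of $r_t$ is
\[
\partial_tr+\tfrac12\nabla\Tr(A_tG_1)+G_1A_t\bary(\mu_t)=\nabla\omega+G_1A_te_t ,
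\]
whereas $\bary(\mu_t)$ is a martingale. So on $\{t\le\tau\}$, $e_t$ is the conditional expectation of
\[
e_\tau+\int_t^\tau(\nabla\omega+G_1A_se_s)\,ds .
\]
If $\tau=T+1$, then $e_\tau=0$, since both vectors equal $\tanh Y_{T+1}$. Otherwise $\|e_\tau\|\le2\sqrt N$, and this case has probability at most $1/N$. Hence $u(t)=\E[\|e_t\|;\,t\le\tau]$ satisfies $u(t)\le C+C\int_t^{T+1}u(s)\,ds$. Gronwall's inequality gives $u(t_0)\le C$.
\end{proof}

Call $(t,y)$ \emph{good} if $p_{\rho-a}(t,y)\le e^{-c_0N/2}$. Every $(0,h)$ with $\|h\|\le a\sqrt N$ is good.

\begin{lemma}\label{lem:entstab}
If $(t,y)$ is good and $\mu=\mu_{\theta_tJ,y}$, then $\|\bary\nu-\bary\mu\|^2\le C\KL(\nu\|\mu)$ for all $\nu$.
\end{lemma}
\begin{proof}
By the variational formula for entropy, it suffices to show that $\ell(u)=\log\E_\mu e^{\langle u,x-\bary\mu\rangle}$ is at most $C\|u\|^2$. By \eqref{eq:shift}, Lemma~\ref{lem:mean} applies throughout the ball of radius $a\sqrt N$ about $y$. So $\|\nabla\ell(u)\|\le\|u\|/\gamma+C$ there, which settles $1\le\|u\|\le a\sqrt N$. In particular $\E e^{|Z|}\le C$ for each centered unit linear form $Z$. The inequality $e^{sZ}\le1+sZ+s^2e^{|Z|}$ for $|s|\le1$ settles $\|u\|\le1$. For $\|u\|\ge a\sqrt N$, use $\ell(u)\le2\sqrt N\|u\|$.
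\end{proof}

\subsection{Exponentially small sets}

The next estimate is coarser than Lemma~\ref{lem:entstab}, but it involves the Dirichlet form in place of the entropy. We prove it in Appendix~\ref{app:stationary}.

\begin{lemma}\label{lem:stationary}
For each $\eta>0$ there is $C_\eta$ such that the following holds for large $N$. If $(\theta,y)$ is $(\rho/2,\gamma)$-stable, $\mu=\mu_{\theta J,y}$, and $f$ is a probability density, then
\[
\|\bary(f\mu)-\bary(\mu)\|^2\le\eta N+C_\eta\,\cE_\mu(\sqrt f).
\]
\end{lemma}

\begin{lemma}\label{lem:small}
Fix $\eps>0$. Let $\mu=\mu_{J,h}$ with $\|h\|\le a\sqrt N$, and let $p:\{\pm1\}^N\to[0,1]$ satisfy $\E_\mu p\le e^{-\eps N}$. For every function $\phi$,
\[
N\,\E_\mu[\phi^2p]\le C_\eps\,\cE_\mu(\phi)+2Ne^{-\eps N/2}\,\E_\mu\phi^2 .
\]
\end{lemma}
\begin{proof}
We first show that, along any sequence of such measures and densities $f$,
\begin{equation}\label{eq:macro}
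\cE_\mu(\sqrt f)=o(N)\quad\Longrightarrow\quad\Ent_\mu f=o(N).
\end{equation}
Start the process at $(0,h)$, with $\tau$ as in Lemma~\ref{lem:mean}. By (G3),
\begin{equation}\label{eq:dirichlet}
\E_\bQ\frac{\cE_{\mu_t}(\sqrt f)}{\mu_t(f)}=\E\,\cE_{\mu_t}(\sqrt f)\le\cE_\mu(\sqrt f)=o(N).
\end{equation}
Lemma~\ref{lem:stationary} and \eqref{eq:entropy} give $\KL(\bQ_\tau\|\bP_\tau)=o(N)$. Since $\bP(\tau<T+1)\le e^{-c_0N/2}$, data processing gives $\bQ(\tau<T+1)=o(1)$. The integrand in \eqref{eq:entropy} is always $O(N)$, so $\Ent_\mu f-\E\Ent_{\mu_{T+1}}f=o(N)$. Let $e_i\in[0,1]$ be the $i$th summand of $\cE_{\mu_{T+1}}(\sqrt f)/\mu_{T+1}(f)$. By (G4), Cauchy--Schwarz and \eqref{eq:dirichlet},
\[
\E\Ent_{\mu_{T+1}}f\le2\,\E_\bQ\sum_i(1+|Y_{T+1,i}|)e_i\le C\sqrt N\Big(\E_\bQ\sum_ie_i\Big)^{1/2}=o(N).
\]
This proves \eqref{eq:macro}.

A density supported on a set of measure at most $e^{-\eps N/2}$ has entropy at least $\eps N/2$. By \eqref{eq:macro}, every $\psi\ge0$ supported on such a set therefore satisfies $N\E_\mu\psi^2\le C_\eps\cE_\mu(\psi)$. Apply this to $\psi=(|\phi|-R)_+$ with $R^2=e^{\eps N/2}\E_\mu\phi^2$. The lemma follows from $\phi^2\le2R^2+2\psi^2$ and $\cE_\mu(\psi)\le\cE_\mu(\phi)$.
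\end{proof}

\subsection{Proof of Theorem~\ref{th:criterion}}

\parhead{The case $E=0$.} Let $\mu=\mu_{J,h}$ with $\|h\|\le a\sqrt N$, let $f$ be a probability density, and put $\phi=\sqrt f-1$. Start the process at $(0,h)$. Let $p_t(x)$ be the probability that $(t,Y_t)$ is not good, given $x$. The Markov property and Markov's inequality give
\[
\E_\mu p_t\le e^{c_0N/2}p_{\rho-a}(0,h)\le e^{-c_0N/4}.
\]
At good times we use Lemma~\ref{lem:entstab}. At all times, writing the covariance with two replicas and applying Cauchy--Schwarz gives
\[
\mu_t(f)\,\|\bary\nu_t-\bary\mu_t\|^2=\frac{\|\Cov_{\mu_t}(f,x)\|^2}{\mu_t(f)}\le8N\Var_{\mu_t}\sqrt f\le8N\mu_t(\phi^2).
\]
By \eqref{eq:entropy}, Lemma~\ref{lem:small} and (G2), the function $H(t)=\E\Ent_{\mu_t}f$ satisfies
\[
-H'(t)\le CH(t)+CN\,\E_\mu[\phi^2p_t]\le CH(t)+C\,\cD_\mu(f)+o(1)H(0).
\]
By (G3) and (G4), $H(T+1)\le\cD_\mu(f)$. Integrating and absorbing the $o(1)$ term gives $H(0)\le C\cD_\mu(f)$. So $\mu_{J,h}$ satisfies $\AT(C)$ for all $\|h\|\le a\sqrt N$.

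\parhead{General $E$.} We use \cite[Theorem 1.4]{BP24}: a probability density $e^{-U-R}$ on $\R^N$, with $U$ $\alpha$-strongly convex and $R$ $L$-Lipschitz, is the image of the standard Gaussian under a map whose Lipschitz constant depends only on $\alpha$ and $L$. It thus satisfies a log-Sobolev inequality with a constant depending only on $\alpha$ and $L$. The same holds for such a density on a ball with $U$ smooth: extend $U$ and $R$, add $n$ times the squared distance to the ball, and let $n\to\infty$.

Choose $\eps_0\le\gamma/6$ with $\eps_0+3\sqrt{3\eps_0}\le a$. This depends only on $\rho,\gamma,c_0$. Let $\|E\|\le\eps_0$ and $\|h\|\le\eps_0\sqrt N$, and put $A=E+2\eps_0$, so that $0\preceq A\preceq3\eps_0$. Draw $x\sim\mu_{J+E,h}$, let $Z=A^{1/2}x+g$ with $g\sim\cN(0,I)$, and condition on $\|Z\|\le3\sqrt N$. This event has probability at least $1/2$ given any $x$. By (G3), it suffices to prove $\AT(C)$ for the conditioned law $\mu'$ of $x$.

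Given $Z=z$, the law of $x$ is $\mu^z=\mu_{J,y(z)}$, where $y(z)=h+A^{1/2}z$ has norm at most $a\sqrt N$. The density of $Z$ on the ball is proportional to $\exp(-\|z\|^2/2+F(y(z)))$, where $F$ is the log-partition function of $\mu_{J,\cdot}$. By Lemma~\ref{lem:mean}, $F-F_{\mathrm{TAP}}$ is $C$-Lipschitz at these fields. The function $\|z\|^2/2-F_{\mathrm{TAP}}(0,y(z))$ has Hessian at least $1-3\eps_0/\gamma\ge1/2$. So $Z$ satisfies a log-Sobolev inequality with a bounded constant. With Lemma~\ref{lem:entstab}, this gives
\[
\Ent\big(\mu^Z(f)\big)\le C\,\E\frac{\|A^{1/2}\Cov_{\mu^Z}(f,x)\|^2}{\mu^Z(f)}\le C\,\E\Ent_{\mu^Z}f .
\]
Finally, the chain rule, the case $E=0$ and (G3) give
\[
\Ent_{\mu'}f=\E\Ent_{\mu^Z}f+\Ent\big(\mu^Z(f)\big)\le C\,\E\,\cD_{\mu^Z}(f)\le C\,\cD_{\mu'}(f).
\]
This completes the proof. \qed

\begin{thebibliography}{DHMR26}\small
\bibitem[AGZ10]{AGZ10} G. Anderson, A. Guionnet, O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge, 2010.
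\bibitem[AKV24]{AKV24} N. Anari, F. Koehler, T.-D. Vuong. Trickle-down in localization schemes and applications. STOC 2024.
\bibitem[ALR87]{ALR87} M. Aizenman, J. Lebowitz, D. Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. \emph{Comm. Math. Phys.}, 1987.
\bibitem[BB19]{BB19} R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.}, 2019.
\bibitem[BLO26]{BLO26} M. Boban, A. Li, S. Oveis Gharan. Rank-1-perturbed trickledown theorems. arXiv:2609.13138.
\bibitem[BP24]{BP24} G. Brigati, F. Pedrotti. Heat flow, log-concavity, and Lipschitz transport maps. arXiv:2404.15205.
\bibitem[BvH24]{BvH24} T. Brailovskaya, R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.}, 2024.
\bibitem[CE22]{CE22} Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
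\bibitem[Cel24]{Cel24} M. Celentano. Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. \emph{Ann. Probab.}, 2024.
\bibitem[CH06]{CH06} P. Carmona, Y. Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2006.
\bibitem[Cha05]{Cha05} S. Chatterjee. A simple invariance theorem. Preprint, 2005.
\bibitem[DHMR26]{DHMR26} H. Du, B. Huang, S. Mohanty, A. Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.
\bibitem[DLSS26]{DLSS26} E. Davies, H. Lee, J. S. Sandhu, J. Shi. Potential Hessian ascent III. arXiv:2605.03718.
\bibitem[EKZ22]{EKZ22} R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap. \emph{Probab. Theory Related Fields}, 2022.
\bibitem[Eld13]{Eld13} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 2013.
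\bibitem[EM22]{EM22} A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory}, 2022.
\bibitem[EMS22]{EMS22} A. El Alaoui, A. Montanari, M. Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. FOCS 2022.
\bibitem[HLY26]{HLY26} Z. Hou, J. Liu, Y. Yu. Simulated annealing and weak Poincar\'e inequalities with inverse-polynomial accuracy for the Sherrington--Kirkpatrick model. arXiv:2610.09882.
\bibitem[LP17]{LP17} D. Levin, Y. Peres. \emph{Markov Chains and Mixing Times}, 2nd ed. AMS, 2017.
\bibitem[LSS26]{LSS26} H. Lee, J. S. Sandhu, J. Shi. Potential Hessian ascent IV. arXiv:2609.30590.
\bibitem[Ma\"i07]{Mai07} M. Ma\"ida. Large deviations for the largest eigenvalue of rank one deformations of Gaussian ensembles. \emph{Electron. J. Probab.}, 2007.
\bibitem[Ope26a]{Ope26a} OpenAI. A spectral gap throughout the high-temperature Sherrington--Kirkpatrick phase. Preprint, github.com/openai/math, 2026.
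\bibitem[Ope26b]{Ope26b} OpenAI. Cutoff throughout the high-temperature Sherrington--Kirkpatrick phase. Preprint, github.com/openai/math, 2026.
\bibitem[RV13]{RV13} M. Rudelson, R. Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.}, 2013.
\bibitem[Ver18]{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge, 2018.
\end{thebibliography}

\appendix
\section{Deferred proofs}

\subsection{Uniform matrix estimates}\label{app:matrix}

Let $\Pi$ be the Frobenius projection onto the convex set of symmetric matrices of norm at most $3$. It is a contraction, and the event $\Pi J=J$ is overwhelming. In Frobenius norm, $\Pi J$ is a $CN^{-1/2}$-Lipschitz function of the array $(g_{ik})$.

\begin{proof}[Proof of Lemma~\ref{lem:words}]
For deterministic bounded diagonals, a Wigner matrix is asymptotically free from them \cite[Theorem 5.4.5]{AGZ10}. That is, the normalized trace minus the free value tends to zero in probability. Passing to subsequences shows that this is uniform over the choice of diagonals. With $\Pi J$ in place of $J$, the normalized trace is $C_k/N$-Lipschitz in the array. Deviations of size $N^{-1/4}$ from its mean thus have probability $e^{-c_kN^{3/2}}$. Take a union bound over an $\ell^\infty$ net of mesh $N^{-1/4}$, which has $e^{O_k(N\log N)}$ points, and let the maximal degree grow slowly with $N$.
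\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
(a) By continuity assume all $w_i>0$, and put $\gamma'=1-\beta$. For Gaussian disorder, Sudakov--Fernique and completing the square give
\begin{align*}
\E\lambda_{\max}(\theta J-V^{-1})&\le\E\max_{\|u\|=1}\Big[\frac{2\theta\beta}{\sqrt N}\langle g,u\rangle-\sum_i\Big(\frac1{v_i}-\gamma'\Big)u_i^2\Big]-\gamma'\\
&\le\frac{\theta^2\beta^2}N\sum_i\frac{v_i}{1-\gamma'v_i}-\gamma'\le\theta^2\beta^2\bar v-(1-\beta)^2 .
\end{align*}
Now use Fact~\ref{fact:bvh} (or Gaussian concentration), then \eqref{eq:normalize} and a fixed grid in $\theta$.

(b) \emph{Fluctuations.} Choose a smooth compactly supported $\phi$ equal to $1/u$ near $[\min(\gamma,\gamma_*),5]$. Define $\widehat\omega_l$ by replacing $J$ by $\Pi J$ and $\widehat K^{-1}$ by $\phi(\widehat K)$. For $p=(w,\theta,u)$ with $\|u\|\le1$, let $X_p=\langle u,\nabla_w\widehat\omega_l\rangle$. Use the metric $d(p,p')=\|w-w'\|_\infty+|\theta-\theta'|+\|u-u'\|$.

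Write $\phi(\widehat K)$ as a Fourier integral of $e^{is\widehat K}$ and differentiate by Duhamel's formula. A derivative in $w$ along $u$ contributes a factor of Frobenius norm $O(\|u\|)$; note that the derivative of $\bar v$ is $O(\|u\|/\sqrt N)$. A derivative in $J$ along $H$ contributes a factor of Frobenius norm $O(\|H\|_F)$. If both fall on the same factor, it has trace norm $O(\|u\|\|H\|_F)$. A further derivative along $(\dot w,\dot\theta)$ multiplies these bounds by $O(\|\dot w\|_\infty+|\dot\theta|)$. All other factors are bounded in operator norm. By H\"older's inequality for the trace, $X_p-X_{p'}$ is $CN^{-1/2}d(p,p')$-Lipschitz in the array.

The covering numbers of the parameter set are at most $(C/\eps)^{2N+1}$, and $X_p=0$ when $u=0$. Dudley's inequality gives $\sup_p|X_p-\E X_p|\le C$ with probability at least $1-e^{-N}$. It remains to prove $|\E X_p|\le C$. The bound on $|\omega_l|$ then follows by integrating $\nabla\widehat\omega_l$ from $w=0$. Since $X_p$ is concentrated, it suffices to show that for fixed $(w,\theta)$ we have $\|\nabla_v\omega_l\|\le C$ with probability at least $1/2$.

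\emph{A fixed parameter.} Treat $a$ as an independent variable in $\widehat K=I+W(a-\theta J)W$, to be evaluated at $a=\theta^2\beta^2\bar v$. Let $\partial$ stand for $\partial_a$ or $\partial_\theta$. With $L=\log\det\widehat K$, we have $\partial_aL=\Tr G$ and $\partial_\theta L=-\Tr(JG)$. Let $G^{(i)}$ be the version of $G$ with site $i$ removed, and let $J_i$ be the $i$th row of $J$. Schur's formula gives
\[
G_{ii}=\frac{v_i}{1+v_is_i},\qquad\partial_{v_i}L=\frac{s_i}{1+v_is_i},\qquad s_i=a-\theta^2\langle J_i,G^{(i)}J_i\rangle .
\]

Work on the event that $\|J\|\le3$ and $\widehat K\succeq\gamma_*$. There $1+v_is_i\ge\gamma_*$. The difference $\Tr G-\Tr G^{(i)}=G_{ii}(1+\theta^2\|G^{(i)}J_i\|^2)$ is bounded, and so is its $\partial$-derivative. The event implies the corresponding event for the minor, which is independent of $J_i$. For a bounded matrix $M$ independent of $J_i$, the form $\langle J_i,MJ_i\rangle$ has mean $\beta^2\tr M$ and variance $O(1/N)$. Set $s=a-\theta^2\beta^2\tr G$. By Markov's inequality, with probability at least $3/4$,
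\begin{equation}\label{eq:schur}
\sum_i\big(|s_i-s|^2+|\partial s_i-\partial s|^2\big)\le C\qquad\text{for both choices of }\partial .
\end{equation}

At $a=\theta^2\beta^2\bar v$, summing the formula for $G_{ii}$ gives
\[
s=\frac{\theta^2\beta^2}N\sum_i\frac{v_i^2s_i}{1+v_is_i}=s\cdot\frac{\theta^2\beta^2}N\sum_i\frac{v_i^2}{1+v_is_i}+O(N^{-1/2}).
\]
If $s\ge\beta-1$, then $1+v_is\ge\beta$, so the coefficient of $s$ on the right is at most $\beta+o(1)$. Thus either $|s|\le CN^{-1/2}$ or $s<\beta-1$. The variable $-\theta^2\beta^2\widehat\omega_1/N$ equals $s$ on our event and is concentrated. Its mean is continuous in $\theta$ and vanishes at $\theta=0$. By the dichotomy, which holds for every $\theta$, this mean stays $o(1)$. So the second alternative has probability $o(1)$.

With probability at least $1/2$ we therefore have \eqref{eq:schur}, $\sum_is_i^2\le C$ and $\tr G=\bar v+O(N^{-1/2})$. Including the dependence of $a$ on $v$,
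\[
\frac d{dv_i}\,\partial L=\frac{\partial s_i}{(1+v_is_i)^2}+\theta^2\beta^2\,\partial\tr G=\partial s+\theta^2\beta^2\,\partial\tr G+\eps_i,\qquad\sum_i\eps_i^2\le C .
\]
The main term is $1$ for $\partial=\partial_a$, and is $-2\theta\beta^2\bar v+O(N^{-1/2})$ for $\partial=\partial_\theta$. In $\omega_1=\partial_aL-N\bar v$ and $\omega_2=-\partial_\theta L-\theta\beta^2N\bar v^2$, these cancel the derivatives of the second terms. Hence $\|\nabla_v\omega_l\|\le C$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stationary}}\label{app:stationary}

The left side is at most $4N$. So it suffices to show that along any sequence with $\cE_\mu(\sqrt f)=o(N)$, the measure $\nu=f\mu$ satisfies $\|\bary\nu-r(\theta,y)\|=o(\sqrt N)$; this includes $f=1$. Replacing $(J,\beta)$ by $(\theta J,\theta\beta)$, we suppress $\theta$. All estimates are uniform in it. Expectations below are under $\nu$.

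Starting from $m^0=x$, so that $b_0=0$, define
\begin{gather*}
h^{k+1}=Jm^k+y-b_km^{k-1},\qquad m^{k+1}=\tanh h^{k+1},\qquad b_k=b(m^k),\\
R_k=m^{k-1}-m^k,\qquad\sigma_k=b_k-b_{k-1}.
\end{gather*}
Terms multiplied by $b_0$ are omitted. We will show that the $R_k$ behave like martingale differences. The index $k$ stays bounded as $N\to\infty$.

\parhead{Step 1: Jacobians.} Let $V_k=\diag(1-(m^k)^2)$, $M_0=I$, $H_{k+1}=JM_k-b_kM_{k-1}$, and $M_k=V_kH_k$ for $k\ge1$. A \emph{polynomial} is a bounded linear combination of boundedly many words, possibly depending on $x$. For a polynomial $\Theta$ of degree less than $k$ and bounded diagonal $D,D'$, we claim
\begin{align}
\tr(H_k\Theta)&=o(1),\label{eq:w1}\\
\tr(H_k\Theta JD)&=\beta^2\tr(D)\tr(M_{k-1}\Theta)+o(1),\label{eq:w2}\\
|\tr(H_kD'H_k^\top D)|&\le|\tr D|\,|\tr D'|+o(1).\label{eq:w3}
\end{align}
Indeed, $H_k$ is obtained from $JV_{k-1}J\cdots V_1J$ by summing, with signs, over all ways to contract disjoint adjacent pairs of $J$'s. By inclusion--exclusion, a free value involving $H_k$ retains only the pairings in which no two of its $J$'s are paired together. In \eqref{eq:w1} there are none. In \eqref{eq:w2} and \eqref{eq:w3} only the fully nested pairing can remain. Now apply Lemma~\ref{lem:words}.

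Next, the fourth powers of the entries of $H_k$ sum to $o(N)$. Otherwise, for some fixed $\eps>0$ and along a subsequence, it has $\eps N$ entries of modulus at least $\eps$. Its rows and columns have bounded norm, so for any small $\delta$ we can choose $\delta N$ of these entries in distinct rows and columns. Taking the indicators of those rows and columns in \eqref{eq:w3} gives $\eps^2\delta\le\delta^2+o(1)$, which is false.

For a vector field $U$ on the cube, let $\partial_lU$ be half the difference of its values at $x_l=1$ and $x_l=-1$, and let $\mathsf DU=(\partial_lU_i)_{il}$. Then
\[
\partial_l(\phi\psi)=\phi\,\partial_l\psi+\psi\,\partial_l\phi-2x_l\,\partial_l\phi\,\partial_l\psi .
\]
Write $\mathsf DU\simeq H$ if, uniformly in $x$, we have $\|\mathsf DU\|=O(1)$, $\|\mathsf DU-H\|_F=o(\sqrt N)$ and $\sum_{i,l}(\partial_lU_i)^4=o(N)$.

Apply a function with bounded first and second derivatives entrywise to such fields. The error in the chain rule is entrywise $O((\partial_lU_i)^2)$. It has bounded operator norm by the Schur test, and Frobenius norm $o(\sqrt N)$. A scalar such as $b_k$ is the average of a field with bounded Jacobian, so its gradient has norm $O(N^{-1/2})$. Differentiating it contributes only $O(1)$ in Frobenius norm. By induction, for $k\ge1$ and smooth $\psi$ with bounded derivatives,
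\begin{equation}\label{eq:jac}
\mathsf Dh^k\simeq H_k,\qquad\mathsf Dm^k\simeq M_k,\qquad\mathsf D\psi(h^k,h^{k+1},\sigma_k)\simeq\diag(\psi_1)H_k+\diag(\psi_2)H_{k+1},
\end{equation}
where $\psi_1,\psi_2$ are the first two partial derivatives.

\parhead{Step 2: Integration by parts.} For a field $R$ and a polynomial $\Theta$, write $R\sim\Theta$ if
\[
\E\langle R,U\rangle=\E\langle\Theta,\mathsf DU\rangle+o(N)
\]
whenever $\|U\|$ and $\|\mathsf DU\|_F$ are $O(\sqrt N)$ pointwise. This relation is linear, and it is unaffected by changing $R$ by a field of expected norm $o(\sqrt N)$. If $R\sim\Theta$, then:
\begin{enumerate}[label=(\roman*),nosep]
\item $JR\sim J\Theta$;
\item $\phi R\sim\phi\Theta$ for a bounded scalar function $\phi$ with all $|\partial_l\phi|=O(N^{-1/2})$;
\item $\psi R-\diag(\Theta\,\mathsf D\psi^\top)\sim\diag(\psi)\Theta$ for a bounded field $\psi$ as in \eqref{eq:jac}, where $\psi R$ is the entrywise product and the diagonal of a matrix is read as a vector.
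\end{enumerate}
To prove these, test against $JU$, $\phi U$ and $\psi U$. In (ii) the extra terms are $O(\sqrt N)$. In (iii) the last term of the product rule is at most $2\|\mathsf DU\|_F(\sum\Theta_{il}^4)^{1/4}(\sum(\partial_l\psi_i)^4)^{1/4}=o(N)$.

Let $a_i=\E_\nu[x_i\mid x_{-i}]$, and note that $m^1_i=\E_\mu[x_i\mid x_{-i}]$. The $i$th term of $\cE_\mu(\sqrt f)$ equals $\E_\nu(1-\mathrm{BC}_i^2)$, where $\mathrm{BC}_i$ is the Hellinger affinity of the two conditional laws. As $1-\mathrm{BC}_i^2$ bounds their squared total variation distance, $\E\|a-m^1\|^2\le4\cE_\mu(\sqrt f)=o(N)$. The exact identity $\E(x_i-a_i)U_i=\E(1-a_i^2)\partial_iU_i$ now gives $R_1\sim V_1$.

\parhead{Step 3: Induction.} We show that $R_k\sim\Theta_k$ for a polynomial $\Theta_k$ of degree less than $k$ that changes by $O(1)$ in Frobenius norm under a spin flip. Suppose this holds up to $k$.

For $l\in\{k-1,k\}$, the scalar $\phi=N^{-1}(\langle R_k,m^l\rangle-\langle\Theta_k,M_l\rangle)$ is admissible in (ii). Testing against $m^l$ gives $\E\phi^2=o(1)$. With \eqref{eq:w1} and $\sigma_k=\beta^2\langle R_k,m^{k-1}+m^k\rangle/N$, we obtain, with errors in $L^2(\nu)$,
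\begin{equation}\label{eq:orth}
\langle R_k,m^k\rangle=o(N),\qquad\sigma_k=\beta^2\tr(M_{k-1}\Theta_k^\top)+o(1).
\end{equation}
The recursion and rules (i) and (ii) give
\begin{equation}\label{eq:increment}
h^k-h^{k+1}-\sigma_km^k=JR_k-b_{k-1}R_{k-1}+\sigma_kR_k\ \sim\ \Xi:=J\Theta_k-b_{k-1}\Theta_{k-1}+\sigma_k\Theta_k .
\end{equation}
By \eqref{eq:w1}, \eqref{eq:w2} and \eqref{eq:orth}, the vectors $\diag(\Xi H_{k+1}^\top)$ and $\diag(\Xi H_k^\top)-\sigma_k\one$ have expected $\ell^1$ norm $o(N)$. Their entries are bounded, so their expected $\ell^2$ norms are $o(\sqrt N)$. Define
\[
\psi(u,u',\sigma)=\frac1{\cosh u\cosh u'}\int_0^1\cosh\big(s(u-u')\big)\,e^{\sigma(1-s^2)/2}\,ds .
\]
For $|\sigma|\le1$, this function and its derivatives are bounded. Integrating the $s$-derivative of $\sinh(s(u-u'))e^{\sigma(1-s^2)/2}$ shows that
\[
(u-u'-\sigma\tanh u)\,\psi-\sigma\psi_1=\tanh u-\tanh u' .
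\]
Apply (iii) to \eqref{eq:increment} with $\psi(h^k,h^{k+1},\sigma_k)$, and use \eqref{eq:jac}. The result is $R_{k+1}\sim\Theta_{k+1}:=\diag(\psi)\Xi$, which closes the induction.

\parhead{Step 4: Conclusion.} Testing against constant fields gives $\|\E R_k\|=o(\sqrt N)$. Hence $\|\bary\nu-\E m^k\|=o(\sqrt N)$ for each $k$. By \eqref{eq:orth},
\[
\E\|R_k\|^2=\E\|m^{k-1}\|^2-\E\|m^k\|^2+o(N).
\]
These telescope. So for any fixed $n\ge3$ there is $2\le k\le n$ with $\E(\|R_{k-1}\|^2+\|R_k\|^2)\le4N/n$. Now $\Psi(m^k)-y=h^k-h^{k+1}-b_kR_k$ and $|\sigma_k|\le2\|R_k\|/\sqrt N$. By \eqref{eq:increment},
\[
\|\Psi(m^k)-y\|\le C(\|R_{k-1}\|+\|R_k\|),
\]
with $C$ independent of $k$. Lemma~\ref{lem:root} gives $\E\|m^k-r\|\le C\sqrt{N/n}$. Letting $N\to\infty$ and then $n\to\infty$ finishes the proof. \qed

\subsection{Proof of Theorem~\ref{th:sharp}}

We proved (a)$\Rightarrow$(b) in Section~\ref{sec:prelim}. Since $\E\sum|J_{ik}|=O(N^{3/2})$, we have $\min\mu_{J,0}\ge e^{-N^2}$ with probability $1-o(1)$, and (G1) gives (b)$\Rightarrow$(c). The bound $\tmix(\delta)\ge(\trel-1)\log(1/(2\delta))$ for reversible chains \cite[Theorem 12.5]{LP17} gives (c)$\Rightarrow$(d).

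Suppose (a) fails, and fix $L\ge1$. Along a subsequence, $N^2\,\bP(|J_{12}|>L)\to\infty$. So with probability $1-o(1)$ some entry exceeds $L$ in modulus. Condition on the position $(i,k)$ of the first such entry in a fixed ordering. The other entries remain independent, and each has either its original law or that law conditioned on modulus at most $L$. Their variances and the moduli of their means are thus at most $2/N$.

Let $\langle\cdot\rangle$ be the Gibbs average with spin $i$ removed, which is independent of row $i$. Then $\ell=\sum_{l\ne i,k}J_{il}x_l$ satisfies $\E\langle\ell^2\rangle\le6$. With $u=J_{ik}x_k+\ell$,
\[
\cE_{\mu_{J,0}}(x_i)=\frac{\langle\sech u\rangle}{\langle\cosh u\rangle}\le\sech(L/2)+\frac{4\langle\ell^2\rangle}{L^2}.
\]
This has expectation at most $C/L^2$, while $\Var x_i=1$ by symmetry. Hence, along the subsequence, $\trel/N\ge cL^2$ with probability at least $1/2-o(1)$. As $L$ is arbitrary, (d) fails. \qed

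\end{document}
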